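\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\Whit}{\mathsf{Whit}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\DS}{\operatorname{DS}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\renewcommand{\mod}{\text{--}\mathsf{mod}}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
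\newtheorem{pro}[subsubsection]{Proposition}
\newtheorem{conj}[subsubsection]{Conjecture}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\theoremstyle{remark}
\newtheorem{re}[subsubsection]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A kernel for local quantum geometric Langlands duality for $GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The local quantum geometric Langlands correspondence should be given by a category with commuting actions of two dual loop groups, whose Whittaker model on either side is the category of all smooth Kac--Moody modules on the other. We construct such an abelian category for $GL_n$, at every noncritical multiple of the trace form and with no bound on ramification. It is the module category of a vertex algebra of the kind predicted by Stoyanovsky, which we construct at all these levels, including the rational ones.
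\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $G$ be a complex reductive group and $\kappa$ a nondegenerate level, measured from the critical level. Quantum geometric Langlands duality compares the loop group $\fL G$ at level $\kappa$ with the loop group of $\check G$ at the dual level $\check\kappa$.

Its best understood local instances are the Feigin--Frenkel duality of $\sW$-algebras and the fundamental local equivalences
\begin{equation}\label{e:fle}
\Whit_\kappa(\fL G/P)\simeq \widehat{\check\fg}_{\check\kappa}\mod^{\check P}.
\end{equation}
Here $P$ and $\check P$ are dual parahoric subgroups of the arc groups. Campbell, Dhillon and Raskin \cite{CDR} proved \eqref{e:fle} at all good levels, and so at all nondegenerate levels in type $A$. The modules that occur in \eqref{e:fle} are tamely ramified.

\subsection{}
Gaitsgory proposed that both results are shadows of one object, which sees every smooth module. See Section 3 of \cite{Ga}, around Conjecture 3.13.

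\begin{conj}\label{c:main}
There is a category $\sM$ with commuting actions of $\fL G$ at level $\kappa$ and of $\fL\check G$ at level $\check\kappa$, together with equivariant equivalences
\[
\Whit_G(\sM)\simeq \widehat{\check\fg}_{\check\kappa}\mod
\qquad\text{and}\qquad
\Whit_{\check G}(\sM)\simeq \widehat{\fg}_{\kappa}\mod.
\]
\end{conj}

The category $\sM$ is meant to be the kernel of the local correspondence. Taking Whittaker models on both sides should give Feigin--Frenkel duality. Taking $\check P$-invariants in the first equivalence should give \eqref{e:fle}.

We take $G=\check G=GL_n$, and write $\kappa\in\C^\times$ for the level $\kappa\cdot\tr(xy)$. The dual level is $\kappa^{-1}$. We work with abelian categories carrying Harish-Chandra actions, as Frenkel and Gaitsgory do in \cite{FG}; see Section \ref{s:prelim} for definitions.

\begin{thA}
For $G=GL_n$ and every $\kappa\in\C^\times$, Conjecture \ref{c:main} holds for abelian categories.
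\end{thA}

\subsection{}
Stoyanovsky \cite{St} suggested that $\sM$ should come from a chiral algebra with two commuting affine actions, whose Drinfeld--Sokolov reduction for either action is the other affine algebra. Creutzig and Gaiotto \cite{CG} refined this by inserting a lattice algebra, which does not affect module categories. For $GL_n$ it is the algebra $F$ of $n$ charged free fermions.

Write $V^c$ for the affine vertex algebra of $\mathfrak{gl}_n$ at level $c$, and $V^c_\lambda$ for its Weyl modules. Write $\DS$ for Drinfeld--Sokolov reduction, which we perform one column at a time (Section \ref{ss:column}).

\begin{thB}
There is a vertex superalgebra $A$, free over $\C[\kappa^{\pm1}]$, with a homomorphism $V^{\kappa+1}\otimes V^{\kappa^{-1}+1}\to A$, such that both actions are integrable and
\[
\DS_1(A)\simeq V^{\kappa^{-1}}\otimes F,\qquad \DS_2(A)\simeq V^{\kappa}\otimes F.
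\]
In each case the remaining affine action becomes the diagonal one, and the isomorphism persists at every $\kappa\in\C^\times$. Over $\C(\kappa)$ one has $A\simeq\bigoplus_\lambda V_\lambda^{\kappa+1}\otimes V_\lambda^{\kappa^{-1}+1}$.
\end{thB}

The category in Theorem A is that of smooth modules over the specialization of $A$.

\subsubsection{}
These theorems fall short of the full local correspondence in two ways. We do not prove that $\sM$ is an invertible bimodule, which is what an equivalence of $2$-categories would require. We also do not treat the renormalized DG categories used in \cite{CDR}.

\subsection{Related works}

\subsubsection{}
In depth zero, the duality of Whittaker and Kac--Moody categories is \cite{CDR}, and the duality of Hecke categories is due to Dhillon--Li--Yun--Zhu \cite{DLYZ}. The preprint \cite{OAI} announces the global unramified equivalence at irrational levels. We know of no earlier case of Conjecture \ref{c:main} for a nonabelian group.

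\subsubsection{}
The algebra $A$ is a quantum Langlands kernel in the sense of \cite{CG,FGa}. For $SL_2$, Creutzig and Gaiotto obtained it from the superalgebra $D(2,1;\alpha)$. In higher rank, Moriwaki \cite{Mo} constructed such algebras at irrational levels by tensor category methods. Their generic reductions were studied by Arakawa--Creutzig--Feigin \cite{ACF}, using the coset theorem of Arakawa--Creutzig--Linshaw \cite{ACL}.

Thus the generic fibre of $A$ is essentially known. Those constructions rest on the semisimplicity of the Kazhdan--Lusztig category, which fails at rational levels. For $n>2$, the existence of a kernel at all levels appears to be new.

\subsection{Methods}
The main tool is the Kirillov model. For any vertex algebra $B$ with an integrable action of the mirabolic current algebra, an iterated localization of $B$ is $\sD\otimes\DS(B)$, where $\sD$ is a fixed free field algebra. This identifies Whittaker $B$-modules with $\DS(B)$-modules. It also lets us run the reduction backwards, and define $A$ inside $\sD\otimes V^{\kappa^{-1}}\otimes F$.

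Several ideas here are borrowed. Inverse Hamiltonian reduction goes back to Semikhatov and Adamovi\'c \cite{Se,Ad}; see \cite{Fe,BN} for type $A$, and \cite{GJ} for reduction in stages. The column by column treatment of Whittaker models is Beraldo's \cite{Be}. For $B=V^c$, our Theorem \ref{t:skr} is a type $A$ form of Raskin's affine Skryabin theorem \cite{Ra}. The generic part of Proposition \ref{p:coset} and its screening operator proof are from \cite{ACL}. The symbol argument that extends it to all levels follows the model of the computation of the critical centre in \cite{Fr}.

\section{Preliminary material}\label{s:prelim}

\subsection{Notation}

\subsubsection{}
Let $G=GL_n$, with diagonal torus $T$, upper unipotent subgroup $N$, and matrix units $e_{ij}$. Weights and coweights are both identified with $\Z^n$. We write $\alpha_i$ for the simple roots, $\rho$ for half the sum of the positive roots, and $L_\lambda$ for the irreducible representation of highest weight $\lambda$. For an affine algebraic group $H$, put $JH=H[[t]]$, $\fL H=H(\!(t)\!)$ and $\mathfrak h_-=t^{-1}\mathfrak h[t^{-1}]$.

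\subsubsection{}
We work over a commutative $\C$-algebra, usually $\C$, $R=\C[\kappa^{\pm1}]$ or $K=\C(\kappa)$. All vertex algebras and modules are $\Z/2$-graded, and all modules are smooth. A module over a current algebra of $\mathfrak h$ is \emph{integrable} if the action of $\mathfrak h[[t]]$ comes from an algebraic action of $JH$.

The algebra $V^c$ is defined by the form $(c-n)\tr(xy)+\tr(x)\tr(y)$, so $c=0$ is critical. Thus $V^c\mod=\widehat\fg_c\mod$. When $c$ is transcendental, Weyl modules are simple and every integrable module is a direct sum of them.

\subsubsection{}
Let $\pi^c$ be the Heisenberg algebra of $(\ft,c\cdot\tr)$, with Fock modules $\pi^c_\lambda$. The fermion algebra $F$ has $\fg$-currents for the form $\tr(xy)$, and is integrable. It decomposes as $\bigoplus_{\mu\in\Z^n}\pi^1_\mu$, where $\pi^1_\mu$ is generated by a vector $e^\mu$ of degree $|\mu|^2/2$. Every $F$-module is the tensor product of $F$ and a multiplicity space. The diagonal currents give a homomorphism $V^{c+1}\to V^c\otimes F$.

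\subsection{Loop group actions}\label{ss:action}
Let $V^c\to B$ be a homomorphism making $B$ integrable. The coaction $B\to\sO(JG)\otimes B$ is a homomorphism of vertex algebras. A point $g\in G(S(\!(t)\!))$ makes the ring $S$ a module over the vertex algebra $\sO(JG)$. So every $S$-linear $B$-module $X$ has a twist $X^g$.

This defines an action of $\fL G$ on $B\mod$. The currents trivialize it infinitesimally, making it a Harish-Chandra action of level $c$.

For $B=F$ we get $F^g\simeq F\otimes\det_g$ for a super line $\det_g$, the determinant line. Replacing $X^g$ by $X^g\otimes\det_g^{-1}$ lowers the level of an action by one. After this modification,
\begin{equation}\label{e:fermion}
V^c\mod\xrightarrow{\ \sim\ }(V^c\otimes F)\mod,\qquad X\mapsto X\otimes F,
\end{equation}
is an equivariant equivalence of level $c$.

\subsection{Whittaker modules}\label{ss:whit}

\subsubsection{}
Let $P_k\subset GL_k$ be the stabilizer of the row vector $(0,\dots,0,1)$. Its Lie algebra is
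\[
\fp_k=\fu\oplus\fs\oplus\fp_{k-1},\qquad \fu=\langle e_{ik}\rangle_{i<k},\qquad \fs=\langle e_{k-1,j}\rangle_{j<k}.
\]
Define a pronilpotent subalgebra $\fq_k\subset\fp_k(\!(t)\!)$ and a character $\psi$ by
\[
\fq_k=\bigoplus_{i<j\leqslant k}e_{ij}\,t^{i-j}\C[[t]]\ \oplus\bigoplus_{j\leqslant i<k}e_{ij}\,t^{1+i-j}\C[[t]],
\qquad \psi(x)=\sum_i\operatorname{Res}x_{i,i+1}\,dt.
\]
The affine cocycle vanishes on $\fq_k$. We have $\fq_k=\fu'\oplus\fs'\oplus\fq_{k-1}$, where $\fu'$ and $\fs'$ are the intersections with $\fu(\!(t)\!)$ and $\fs(\!(t)\!)$.

A module is \emph{Whittaker} if the action $x\mapsto x-\psi(x)$ of $\fq_n$ integrates to the corresponding prounipotent group $Q$. Such modules form a full subcategory $\Whit(B\mod)\subset B\mod$.

\begin{re}
This is a compact model of the usual $(\fL N,\psi)$-invariants, which do not lie in the heart of the $t$-structure. Indeed, let $\mathscr C$ be a DG category with an action of $\fL G$. By Fourier transform, its $(\fu',\psi)$-invariants are a module over $D$-modules on the affine space of extensions of $\psi|_{\fu'}$ to $\fu(\!(t)\!)$. The group $\exp(\fs')$ acts simply transitively on that space. So the $(\fu'\oplus\fs',\psi)$-invariants are the fibre at $\psi$, that is, the $(\fu(\!(t)\!),\psi)$-invariants. Induction on $k$ gives $\mathscr C^{Q,\psi}\simeq\mathscr C^{\fL N,\psi}$, as in \cite{Be}.
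\end{re}

\subsection{Chiral differential operators}
Let $S$ be an affine algebraic group with Lie algebra $\fs$. Let $\sD_S=U(\widehat\fs)\otimes_{U(\fs[[t]])}\sO(JS)$ be its algebra of chiral differential operators, at any level. For a subgroup $S'\subset JS$ of finite codimension, with Lie algebra $\fs'$, put $\delta_{S'}=U(\widehat\fs)\otimes_{U(\fs')}\sO(S')$.

\begin{lem}[cf. \cite{AG}]\label{l:svn}
Let $X$ be a $\sD_S$-module on which $\fs'$ acts integrably and the ideal of $S'$ in $\sO(\fL S)$ acts locally nilpotently. Then $X=\delta_{S'}\otimes X'$, where $X'$ is the space of vectors killed by both.
\end{lem}

\begin{proof}
By Kashiwara's lemma, $X$ is induced from the subspace killed by the ideal. This subspace is an $S'$-equivariant $\sO(S')$-module, hence equals $\sO(S')\otimes X'$.
\end{proof}

\subsection{Wakimoto modules and $\sW$-algebras}\label{ss:wak}

\subsubsection{}
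Let $M=\sD_N$. It has commuting left and right currents $x^L,x^R$, for $x\in\fn$. The commutant $M^\fn$ of the left currents is generated by the right currents. Let $\ev$ be the functional on $M$ given by the coefficient of the vacuum. It kills $\fn_-^LM$. On $M^\fn$ it is the projection to $T$-weight zero, which is a homomorphism of vertex algebras.

Write $p(h)$, for $h\in\ft$, for the generators of $\pi^c$. The Wakimoto realization \cite[Ch.~6]{Fr} gives a homomorphism $V^c\to M\otimes\pi^c$ and maps $V^c_\lambda\to M\otimes\pi^c_\lambda$ preserving highest weight vectors. The algebra $\fn$ acts by left currents. An element $h\in\ft$ acts by $h^M+p(h)$, where $h^M$ generates conjugation by $JT$.

Filter $M\otimes\pi^c$ by the degree in the currents $x^L$ and $p(h)$. The Wakimoto homomorphism respects PBW filtrations. Its symbol, followed by $\ev$, is restriction of functions from $J\fg$ to $J\ft$.

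\subsubsection{}
Suppose $c$ is transcendental, and let $\Gamma_\mu(z)$ be the vertex operator of weight $\mu$ for $\pi^c$. We use the following known facts.

\begin{enumerate}
\item[(W1)] There is a finite resolution of $V^c_\lambda$ whose $i$th term is $\bigoplus_{\ell(w)=i}M\otimes\pi^c_{w(\lambda+\rho)-\rho}$. For $\lambda=0$, the first differential has components $\oint e^R_{i,i+1}(z)\Gamma_{-\alpha_i}(z)\,dz$. See \cite[Ch.~7]{Fr} and \cite{AF}.
\item[(W2)] The principal $\sW$-algebra is the subalgebra
\[
\sW^c=\bigcap_i\ker\oint\Gamma_{-\alpha_i}=\bigcap_i\ker\oint\Gamma_{c\alpha_i}\subset\pi^c.
\]
See \cite[Ch.~15]{FBZ}. For its conformal vector, $\pi^c_\lambda$ has lowest degree $(\lambda,\lambda+2\rho)/2c-(\lambda,\rho)$.
\item[(W3)] For dominant $\lambda$, the $\sW^c$-submodule $T^c_\lambda\subset\pi^c_\lambda$ generated by the highest weight vector is simple \cite{AF}. These modules are pairwise nonisomorphic. Normalized to start in degree zero, $T^c_\lambda$ has character
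\[
\chi_\lambda(q)=\prod_{\alpha>0}\bigl(1-q^{(\lambda+\rho,\alpha)}\bigr)\prod_{m\geqslant1}(1-q^m)^{-n}.
\]
\item[(W4)] The algebra $\sW^c$ is the tensor product of a rank one Heisenberg algebra and the $\sW$-algebra of $\mathfrak{sl}_n$. The latter is generated by its conformal vector and, if $n\geqslant3$, a primary vector of degree $3$, unique up to scalar. See \cite{ALY}.
\end{enumerate}

\section{The kernel}

\subsection{Overview of the argument}
Sections \ref{ss:column} and \ref{ss:skr} treat an arbitrary integrable vertex algebra $B$. They construct a map $B\to\sD\otimes\DS(B)$, and show that $\Whit(B\mod)\simeq\DS(B)\mod$. After this, Theorem A reduces to Theorem B.

Put
\[
c=\kappa^{-1},\qquad a=\kappa+1,\qquad b=c+1,\qquad\text{so that}\quad 1/a+1/b=1.
\]
Sections \ref{ss:weyl} and \ref{ss:coset} construct a homomorphism $\DS(V^a)\to V^c\otimes F$ over $R$, commuting with the diagonal $V^b$. Hence $V^a\otimes V^b$ maps to $\sD\otimes V^c\otimes F$. In Section \ref{ss:constr} we define $A$ by adjoining two bifundamental fields to its image. The first isomorphism of Theorem B then holds by construction.

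The second isomorphism follows from a hidden symmetry $\kappa\leftrightarrow\kappa^{-1}$. In Section \ref{ss:sym} we produce this symmetry over $K$, and then show that it has no zeros or poles.

\subsection{Reduction by one column}\label{ss:column}

\subsubsection{}
Fix $2\leqslant k\leqslant n$. Let $V(\fp_k)$ be the current algebra of $\fp_k$ inside the level $c$ affine algebra of $\mathfrak{gl}_k$. In this subsection and the next two, $c$ is arbitrary. Put $u_i=e_{ik}$ and $u=u_{k-1}$. Integrable modules can be localized at $u$, by Lemma \ref{l:loc}.

The group $S\subset GL_{k-1}$ with Lie algebra $\fs$ acts simply transitively on $\{u\neq0\}\subset\fu^*$. We take the base point $u_i=\delta_{i,k-1}$, whose stabilizer in $GL_{k-1}$ is $P_{k-1}$. By PBW, the localized current algebra
\[
\sD_k:=V(\fu\oplus\fs)[u^{-1}]
\]
is an algebra of chiral differential operators on $S$. The subgroup $S'=\exp(\fs')$ of $JS$ is identified with the locus where the modes in $\fu'$ take the values prescribed by $\psi$.

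\subsubsection{}
Let $H_k(X)$ be the BRST cohomology of a module $X$ for the abelian algebra $\fu(\!(t)\!)$. Its differential is $\sum_i\oint(u_i(z)-\delta_{i,k-1})c^i(z)\,dz$, where the $c^i$ are ghosts. For $x\in\fp_{k-1}$, the sum of $x$ and its ghost current commutes with the differential. The ghosts contribute the form $\tr(xy)$, so these sums make $H_k(X)$ a $V(\fp_{k-1})$-module.

For $S''=JS$ or $S'$, the space $H_k(\delta_{S''})$ is free of rank one. Indeed, the modes of the $u_i(z)-\delta_{i,k-1}$ that vanish on $S''$ act cofreely, with invariants $\sO(S'')$. The other modes form a regular sequence in $\sO(S'')$ cutting out the identity.

\begin{pro}\label{p:column}
Let $X$ be an integrable $V(\fp_k)$-module. Then $H_k(X)$ is concentrated in degree zero and integrable, and there is a natural isomorphism
\[
X[u^{-1}]\simeq\sD_k\otimes H_k(X).
\]
The functor $H_k$ is exact and commutes with base change. If $X=B$ is a vertex algebra over $V(\fp_k)$, this is an isomorphism of vertex algebras.
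\end{pro}

\begin{proof}
The group $JS$ carries $u_{(-1)}$ to a unit multiple of itself, plus nonnegative modes of $u$. These modes are locally nilpotent, so $JS$ acts on $X[u^{-1}]$. The nonnegative modes of all the $u_i$ are locally nilpotent on $X[u^{-1}]$. Lemma \ref{l:svn} gives $X[u^{-1}]=\sD_k\otimes X'$. When $X=B$, the space $X'$ is the commutant of $\sD_k$.

The operator $u_{(-1)}$ is homotopic to the identity of the BRST complex. Hence
\[
H_k(X)=H_k(X[u^{-1}])=H_k(\sD_k)\otimes X'=X'.
\]
Exactness and base change follow from the same properties of localization. Finally, $JP_{k-1}$ acts algebraically on the BRST complex.
\end{proof}

\subsubsection{}
Put $\DS=H_2\circ\dots\circ H_n$ and $\sD=\sD_n\otimes\dots\otimes\sD_2$. Iterating the proposition gives natural maps
\[
\iota:X\to\sD\otimes\DS(X),
\]
each a composite of localizations. For vertex algebras $\iota$ is a homomorphism. The universal property of localization gives the following.

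\begin{itemize}
\item[($*$)] Let $X$ be an integrable $V^c$-module and $Y$ a $\DS(V^c)$-module. Then $V^c$-linear maps $X\to\sD\otimes Y$ correspond bijectively to $\DS(V^c)$-linear maps $\DS(X)\to Y$. Injections give injections, and homomorphisms of vertex algebras give homomorphisms.
\end{itemize}

\subsection{The Whittaker model of a vertex algebra}\label{ss:skr}
Let $\delta$ be the tensor product over $k$ of the $\sD_k$-modules $\delta_{S'}$.

\begin{theo}\label{t:skr}
Let $B$ be a vertex algebra over $V(\fp_n)$ which is integrable. Then $Y\mapsto\iota^*(\delta\otimes Y)$ is an equivalence
\[
\DS(B)\mod\xrightarrow{\ \sim\ }\Whit(B\mod).
\]
\end{theo}

\begin{proof}
In this proof, integrability for a subalgebra of $\fq_k$ refers to the action twisted by $\psi$. By induction, it suffices to treat one column. So let $B$ be integrable over $V(\fp_k)$, and put $B'=H_k(B)$.

Let $X$ be a $B$-module that is integrable for $\fu'$ and $\fs'$. Then $u_{(-1)}-1$ and the nonnegative modes of $u$ are locally nilpotent on $X$. By Lemma \ref{l:loc}, $X$ is a module over $B[u^{-1}]=\sD_k\otimes B'$. By Lemma \ref{l:svn}, $X=\delta_{S'}\otimes X'$ for a $B'$-module $X'$. Conversely, every $B'$-module arises this way. It remains to show that $X$ is $\fq_k$-integrable if and only if $X'$ is $\fq_{k-1}$-integrable.

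Let $Z\subset X$ be the subspace on which $\fu'$ acts by $\psi$. It equals $\sO(S')\otimes X'$. The algebra $\fq'=\fs'\oplus\fq_{k-1}$ acts on $Z$, compatibly with its transitive action on $S'$. The stabilizer of the base point is $\fq_{k-1}$, which therefore acts on the fibre $X'$.

This action agrees with the one through $B'$. To see it, let $\xi$ be the ghost vector attached to the lattice $\fu'$. The map $z\mapsto z\otimes\xi$ identifies the fibre of $Z$ with $H_k(X)=X'$. The ghost currents of $\fq_{k-1}$ preserve the line of $\xi$, and so act on it by a character. This character is invariant under $T$ and loop rotation, which have no zero weight on $\fq_{k-1}$. Hence it vanishes.

If $X$ is integrable, so is its subquotient $X'$. Conversely, suppose $X'$ is integrable. Taking jets at the base point identifies $Z$ with the $\fs'$-integrable part of $\Hom_{U(\fq_{k-1})}(U(\fq'),X')$. That part is the algebraic induction of $X'$ to the group $\exp(\fq')$. So $Z$ is $\fq_k$-integrable. The $\fq_k$-integrable vectors of $X$ form a $V(\fp_k)$-submodule, and $Z$ generates $X$. Hence $X$ is integrable.
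\end{proof}

\subsection{Reduction of Weyl modules}\label{ss:weyl}

\begin{lem}\label{l:weyl}
There are a homomorphism $\DS(V^c)\to\pi^c$ and compatible maps $\DS(V^c_\lambda)\to\pi^c_\lambda$, which send the class of the highest weight vector to the highest weight vector. For transcendental $c$, they are isomorphisms onto $\sW^c$ and $T^c_\lambda$.
\end{lem}

\begin{proof}
The functors $H_k$ involve only the currents of $\fn$, so we may apply them to Wakimoto modules. Let $N_k\subset GL_k$ be the upper unipotent group. Writing $N_k=\exp(\fu)N_{k-1}$, we get
\[
\sD_{N_k}=\sD_{\exp(\fu)}\otimes\sD_{N_{k-1}}.
\]
The $u_i$ are the momenta of the first factor, so $H_k$ of that factor is spanned by the vacuum. A current $x\in\fn_{k-1}$ is the sum of a bilinear in the first factor and the left current of $N_{k-1}$. The bilinear plus the ghost current has nonzero weight for the torus of $P_{k-1}$, so its class vanishes. Thus $H_k(\sD_{N_k})=\sD_{N_{k-1}}$, in degree zero, with its left currents.

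It follows that $\DS(M\otimes\pi^c_\lambda)=\pi^c_\lambda$, which gives the maps.

For $i<k-1$, the right current $e^R_{i,i+1}$ lies in $\sD_{N_{k-1}}$. For $i=k-1$ it is $\pm\sum_jy_{j,k-1}u_j$, where the $y_{j,k-1}$ are matrix entries on $N_{k-1}$. Its class is therefore $\pm1$.

Now let $c$ be transcendental. At each stage, all terms of the resolution (W1) have cohomology in degree zero only. So the resolution stays exact. For $\lambda=0$ this gives $\DS(V^c)=\sW^c$, by (W2). In general, $\DS(V^c_\lambda)$ is a submodule of $\pi^c_\lambda$ containing the highest weight vector. Its character is $\chi_\lambda$ by the Weyl denominator formula, so it is $T^c_\lambda$ by (W3).
\end{proof}

\subsubsection{}\label{sss:grading}
Grade $V^c$ by giving the current $e_{ij}$ degree $1+i-j$. The simple root currents then have degree zero. All the constructions above respect this grading, and it induces the usual grading on $\pi^c$.

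\subsection{The coset at all levels}\label{ss:coset}

\subsubsection{}
From now on we work over $R$, with $a,b,c$ as in the overview. Let $V^b$ act diagonally on $V^c\otimes F$. For dominant $\lambda$, put
\[
E_\lambda=\Hom_{V^b}(V^b_\lambda,V^c\otimes F)=\Hom_{JG}(L_\lambda,V^c\otimes F).
\]
We view $E_\lambda$ as the space of singular vectors of weight $\lambda$. It is a saturated $R$-submodule of $V^c\otimes F$, and $E_0$ is the commutant of $V^b$.

Let $j(h)$ be the Cartan currents of $F$. The currents $j-\kappa p$ commute with $j+p$, and generate a copy of $\pi^a$ in $\pi^c\otimes F$. Let $\pi^a_\lambda\subset\pi^c\otimes F$ be the Fock module generated by $e^\lambda$. It is an $R$-direct summand. Over $K$, it consists of the vectors of weight $\lambda$ killed by the positive modes of $j+p$.

\subsubsection{}
The functions $\sO(JN)$ and the diagonal $\fn$-currents generate a second copy of $M$ in $M\otimes F$. By Lemma \ref{l:svn}, its commutant is the image of $F$ under the coaction of $JN$. So there is a $JT$-equivariant automorphism $\Theta$ of $M\otimes F$ which fixes $\sO(JN)$, is the coaction on $F$, and satisfies
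\[
\Theta(x^L+x^F)=x^L,\qquad \Theta(x^R)=x^R\pm x^F,\qquad x\in\fn.
\]
Define
\[
\mm:V^c\otimes F\longrightarrow M\otimes\pi^c\otimes F\xrightarrow{\ \Theta\ }M\otimes\pi^c\otimes F\xrightarrow{\ \ev\ }\pi^c\otimes F.
\]
The map $\mm$ kills $\fn_-(V^c\otimes F)$. For dominant $\lambda$ the vector $e^\lambda$ is $JN$-invariant, so $\mm(1\otimes e^\lambda)=e^\lambda$.

Singular vectors pass through $M^\fn\otimes\pi^c\otimes F$. On $M^\fn$ the functional $\ev$ is multiplicative, and it vanishes on the images of the nonnegative modes of $h^M$. Hence $\mm$ restricts to a homomorphism $E_0\to\pi^a$ and to compatible maps $E_\lambda\to\pi^a_\lambda$.

Put $\Omega=\{0,\ (1,0,\dots,0),\ (0,\dots,0,-1)\}$.

\begin{pro}\label{p:coset}
\leavevmode
\begin{enumerate}
\item Over $K$, the map $\mm$ identifies $E_0$ with $\sW^a$ and $E_\lambda$ with $T^a_\lambda$. Thus $V^c\otimes F=\bigoplus_\lambda T^a_\lambda\otimes V^b_\lambda$.
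\item For $\lambda\in\Omega$, it identifies the $R$-module $E_\lambda$ with the intersection of $T^a_\lambda$ and the $R$-form $\pi^a_\lambda$.
\end{enumerate}
\end{pro}

\begin{proof}
\emph{Step 1.} We show that for $\lambda\in\Omega$ and each value $\kappa\in\C^\times$, the map $\mm$ is injective on singular vectors of weight $\lambda$.

Filter $V^c\otimes F$ by the PBW filtration of $V^c$. The symbol of a nonzero singular vector is a nonzero $JG$-equivariant polynomial map
\[
s:J\fg\to\Hom(L_\lambda,F).
\]
The conjugates of $J\ft$ are dense in $J\fg$, so $s|_{J\ft}\ne0$. For $X\in J\ft$, the map $s(X)$ is $JT$-equivariant. It therefore sends a vector of weight $\mu$ to a multiple of $e^\mu$. The weights of $L_\lambda$ form one Weyl group orbit, so $s|_{J\ft}$ is nonzero on the highest weight vector $v_\lambda$.

By Section \ref{ss:wak}, the function $X\mapsto s(X)v_\lambda$ on $J\ft$ is the top degree part, in the variables $p$, of the image under $\mm$. Here we use that $\Theta$ changes the currents of $M$ only by terms of lower filtration, and that the coaction is trivial at the identity. So the image is nonzero.

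Since $E_\lambda$ is saturated, the map $E_\lambda\to\pi^a_\lambda$ is injective modulo every maximal ideal of $R$. It is thus injective with torsion-free cokernel. Hence (2) follows from (1).

\emph{Step 2.} We now work over $K$. The $V^b$-module $V^c\otimes F$ is semisimple and is induced from the $JG$-module $F$. Taking $\fg_-$-coinvariants gives $E_\lambda\simeq\Hom_G(L_\lambda,F)$ as graded spaces. By the Weyl character formula, $E_\lambda$ has character
\begin{equation}\label{e:char}
\prod_{m\geqslant1}(1-q^m)^{-n}\sum_w(-1)^{\ell(w)}q^{|w(\lambda+\rho)-\rho|^2/2}=q^{|\lambda|^2/2}\chi_\lambda(q).
\end{equation}

The operators in (W1) kill $V^c$, and hence $E_0$. Applying $\Theta$ and $\ev$ shows that $\mm(E_0)$ is killed by
\[
\oint e^F_{i,i+1}(z)\Gamma_{-\alpha_i}(z)\,dz.
\]
The integrand is the vertex operator $\Gamma_{a\alpha_i}(z)$ for the currents $j-\kappa p$. So $\mm(E_0)\subset\sW^a$ by (W2). Equality follows from Step 1 and \eqref{e:char}.

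\emph{Step 3.} Consider the part of $V^c\otimes F$ of weight $\lambda$ and degree $|\lambda|^2/2$. It is spanned by $1\otimes e^\lambda$ modulo $\fn_-(V^c\otimes F)$. Indeed, we may remove all $\fn_-$-currents from the first factor. The second factor then has weight $\lambda+\beta$, with $\beta$ a sum of positive roots, and $|\lambda+\beta|>|\lambda|$ unless $\beta=0$.

By \eqref{e:char} there is a nonzero singular vector of this weight and degree. By semisimplicity it does not lie in $\fg_-(V^c\otimes F)$. So $\mm$ sends it to a nonzero multiple of $e^\lambda$. Thus $\mm(E_\lambda)\supset T^a_\lambda$, and \eqref{e:char} finishes the proof.
\end{proof}

\subsection{Construction of the kernel}\label{ss:constr}

\subsubsection{}
Let $\lambda\in\Omega$. By Lemma \ref{l:weyl}, $\DS(V^a_\lambda)$ maps to the $R$-form $\pi^a_\lambda$, with image in $T^a_\lambda$. By Proposition \ref{p:coset}(2), this is a map $\DS(V^a_\lambda)\to E_\lambda$. Put
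\[
\sE=\sD\otimes V^c\otimes F,
\]
where $\sD$ is formed at level $a$. We obtain maps
\[
f_\lambda:V^a_\lambda\otimes V^b_\lambda\xrightarrow{\ \iota\ }\sD\otimes\DS(V^a_\lambda)\otimes V^b_\lambda\longrightarrow\sD\otimes E_\lambda\otimes V^b_\lambda\longrightarrow\sE.
\]
The map $f_0$ is a homomorphism of vertex algebras, and the other two are maps of modules.

Define $A\subset\sE$ to be the vertex $R$-subalgebra generated by the images of the $f_\lambda$, for $\lambda\in\Omega$. It is free over $R$, being a submodule of a free module. Write $\DS_1$ and $\DS_2$ for the reductions with respect to $V^a$ and $V^b$. Put $A_K=A\otimes_RK$.

\begin{pro}\label{p:first}
Both actions on $A$ are integrable, and $\DS_1(A)=V^c\otimes F$. The algebra $A_K$ is simple, and
\[
A_K\simeq\bigoplus_\lambda V^a_\lambda\otimes V^b_\lambda.
\]
The sum of the two Sugawara vectors is a conformal vector of $A_K$.
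\end{pro}

\begin{proof}
Integrable vectors form a vertex subalgebra, and the generators of $A$ are integrable. By ($*$), $\DS_1(A)$ is a vertex subalgebra of $V^c\otimes F$. It contains the diagonal currents. For the two nonzero $\lambda\in\Omega$, it contains the class of $v_\lambda\otimes L_\lambda$, which is the $G$-span of the fermion $1\otimes e^\lambda$. These vectors generate $V^c\otimes F$.

The module $A_K$ is a direct sum of modules $V^a_\mu\otimes V^b_\lambda$. Apply $\DS_1$, and compare with Proposition \ref{p:coset}(1) using Lemma \ref{l:weyl} and (W3). This gives the stated decomposition.

A nonzero ideal of $A_K$ is a sum of some of these summands. Its reduction is a nonzero ideal of the simple algebra $V^c\otimes F$. So the ideal contains the summand with $\lambda=0$, and is everything.

Let $\partial$ be the translation operator of $A_K$, and $L_{-1}$ the sum of the two Sugawara operators. Then $\partial-L_{-1}$ commutes with all currents, so it is a scalar on each summand. It also has degree one for the grading on $\sE$ coming from Section \ref{sss:grading} and the usual grading on $V^c\otimes F$. Hence it vanishes.
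\end{proof}

\subsection{The symmetry}\label{ss:sym}
Let $A'\subset\sE'=\sD'\otimes V^\kappa\otimes F$ be the result of the same construction with $\kappa^{-1}$ in place of $\kappa$. It also receives $V^a\otimes V^b$, but now $V^a$ acts diagonally. We write $f'_\lambda$ for its generating maps, with the tensor factors in the order $V^a_\lambda\otimes V^b_\lambda$.

\begin{theo}\label{t:sym}
There is an isomorphism $A\simeq A'$ of vertex algebras over $R$, compatible with $V^a\otimes V^b$.
\end{theo}

\begin{proof}
\emph{Step 1. The second reduction over $K$.} Put
\[
H=\DS_2(A_K)=\bigoplus_\lambda V^a_\lambda\otimes T^b_\lambda.
\]
It is simple. Indeed, if $I\subset H$ is a nonzero ideal, then $\iota^{-1}(\sD'\otimes I)$ is a nonzero ideal of $A_K$.

The sum of the conformal vectors of $V^a$ and $\sW^b$ is a conformal vector of $H$. This follows from Proposition \ref{p:first}, because on a Wakimoto module the Sugawara operator $L_{-1}$ is the sum of the translation operators of $M$ and of the Fock module \cite[Ch.~6]{Fr}. By (W2) and $1/a+1/b=1$, the $\lambda$-summand of $H$ has lowest degree
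\[
\frac{(\lambda,\lambda+2\rho)}{2a}+\frac{(\lambda,\lambda+2\rho)}{2b}-(\lambda,\rho)=\frac{|\lambda|^2}{2}.
\]
So $H_0=K$. The space $H_{1/2}$ is spanned by odd vectors $\xi_1,\dots,\xi_n$ and $\xi_1^*,\dots,\xi_n^*$. They are the classes of the vectors $f_\lambda(L_\lambda\otimes v_\lambda)$ for the two nonzero $\lambda\in\Omega$, and so they lie in $\DS_2(A)$. By degree and $G$-invariance, their only singular operator product is
\[
\xi_i(z)\xi^*_j(w)\sim\frac{\gamma\,\delta_{ij}}{z-w},\qquad\text{for some }\gamma\in K.
\]

The space $H_1$ is spanned by the currents of $V^a$, the Heisenberg generator of $\sW^b$, and lowest vectors of summands. All of these are killed by $L_1$. By Li's theorem \cite{Li1}, the simple algebra $H$ has a nondegenerate invariant form. Restricting it to $H_{1/2}$ shows that $\gamma\neq0$.

The vectors $\xi_i$ and $\gamma^{-1}\xi^*_i$ thus generate a copy of $F$ in $H$. The differences between the currents of $V^a$ and those of $F$ commute with $F$, and have level $a-1=\kappa$. We get a homomorphism $V^\kappa\otimes F\to H$. It is injective because its source is simple. It is bijective by \eqref{e:char}, applied with $\kappa$ in place of $c$.

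\emph{Step 2. The isomorphism over $K$.} Step 1 gives an embedding
\[
\sigma:A_K\xrightarrow{\ \iota\ }\sD'\otimes H\simeq\sE'\otimes_RK,
\]
compatible with $V^a$. We check that it is compatible with $V^b$.

The subalgebra $\sW^b\subset H$ is the commutant of $V^a$. The map $\mm$ identifies the same commutant with $\sW^b$. The two identifications differ by a graded automorphism $\tau$ of $\sW^b$. Under both, the multiplicity space of $V^a_\lambda$ is $T^b_\lambda$. So $\tau$ fixes the isomorphism class of every $T^b_\lambda$.

Dominant weights are Zariski dense, so $\tau$ acts trivially on the Zhu algebra. By (W4), $\tau$ fixes the conformal vector of the $\mathfrak{sl}_n$ factor and rescales the generators of degrees $1$ and $3$. These generators have nonzero images in the Zhu algebra. Hence $\tau$ is the identity, and $\sigma$ is compatible with $V^b$.

By ($*$), the space of $V^a\otimes V^b$-linear maps $V^a_\lambda\otimes V^b_\lambda\to\sE'\otimes_RK$ is one-dimensional. So $\sigma f_\lambda$ is a multiple of $f'_\lambda$. Comparing on $H_{1/2}$ gives
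\begin{equation}\label{e:scalars}
\sigma f_{(1,0,\dots,0)}=f'_{(1,0,\dots,0)},\qquad
\sigma f_{(0,\dots,0,-1)}=\gamma\,f'_{(0,\dots,0,-1)}.
\end{equation}
In particular $\sigma$ is an isomorphism $A_K\simeq A'_K$.

\emph{Step 3. Integrality.} By exactness of $\DS_2$,
\[
\gamma\cdot1=(\xi_1)_{(0)}\xi_1^*\in\DS_2(A)\subset\DS_2(\sE)=\sD\otimes\DS(V^c\otimes F).
\]
The right side is torsion-free over $R$. Suppose $\gamma$ has a pole at $\kappa_0\in\C^\times$. Then the vacuum is divisible by $\kappa-\kappa_0$ there. By base change, the vertex algebra $\DS(V^c\otimes F)$ vanishes at $\kappa=\kappa_0$.

But at every level $V^b$ embeds in $V^c\otimes F$, so $\DS(V^b)$ embeds in its reduction. And $\DS(V^b)\neq0$, since it maps to $\pi^b$ preserving the vacuum. This contradiction shows that $\gamma\in R$.

The same argument applies to the corresponding constant $\gamma'$ of $A'$. By \eqref{e:scalars}, the classes in $\DS_1(A_K)=V^c\otimes F$ that define $\gamma'$ are the standard fermions, with the dual ones multiplied by $\gamma^{-1}$. So $\gamma'=\gamma^{-1}$, and $\gamma$ is a unit of $R$. By \eqref{e:scalars}, $\sigma$ matches the generators of $A$ and $A'$ up to units. Hence $\sigma(A)=A'$.
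\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem B]
Proposition \ref{p:first} gives integrability, the generic decomposition, and $\DS_1(A)$. Applied to $A'$, together with Theorem \ref{t:sym}, it gives $\DS_2(A)\simeq V^\kappa\otimes F$. Both isomorphisms specialize to every $\kappa\in\C^\times$, because $\DS$ commutes with base change.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $A_\kappa$ be the specialization of $A$, and put $\sM=A_\kappa\mod$. By Section \ref{ss:action}, it has commuting actions of two copies of $\fL G$, at levels $\kappa+1$ and $\kappa^{-1}+1$. Modify both by the inverse determinant line. Their levels become $\kappa$ and $\kappa^{-1}$, and the Whittaker subcategories are unchanged.

For the first action, Theorem \ref{t:skr}, Theorem B and \eqref{e:fermion} give
\[
\Whit(\sM)\simeq\DS_1(A_\kappa)\mod\simeq(V^{\kappa^{-1}}\otimes F)\mod\simeq\widehat\fg_{\kappa^{-1}}\mod.
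\]
The same holds for $S$-linear modules over any commutative $\C$-algebra $S$.

The homomorphism $\iota:A_\kappa\to\sD\otimes V^{\kappa^{-1}}\otimes F$ sends the second currents to the diagonal currents. It therefore intertwines the second coaction of $JG$ with the diagonal one, which is trivial on $\sD$. So $\iota^*(\delta\otimes Y)^g=\iota^*(\delta\otimes Y^g)$ for $g$ in the second loop group, compatibly with the currents. The equivalence is thus equivariant.

The second action is treated in the same way, using Theorem \ref{t:sym}.
\end{proof}

\begin{re}
Theorem A realizes $\widehat\fg_\kappa\mod$ and $\widehat\fg_{\kappa^{-1}}\mod$ as full subcategories of $\sM$. Their intersection consists of the modules that are Whittaker for both actions. By Theorem \ref{t:skr}, it is equivalent to both $\DS(V^\kappa)\mod$ and $\DS(V^{\kappa^{-1}})\mod$. This is the form of Feigin--Frenkel duality predicted by Conjecture \ref{c:main}.
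\end{re}

\appendix

\section{Localization of vertex algebras}

\subsection{}
Let $B$ be a vertex algebra, and $u\in B$ an even vector with $u_{(m)}u=0$ for $m\geqslant0$. Call a $B$-module \emph{$u$-nilpotent} if the commuting operators $u_{(m)}$, for $m\geqslant0$, are locally nilpotent on it. Assume that $B$ itself is $u$-nilpotent. Write $u_0=u_{(-1)}$ and $X[u^{-1}]=\C[u_0^{\pm1}]\otimes_{\C[u_0]}X$.

The following lemma is proved by polynomial interpolation, as in Mathieu's twisted localization \cite{Ma}.

\begin{lem}\label{l:loc}
Let $X$ be a $u$-nilpotent $B$-module.
\begin{enumerate}
\item $X[u^{-1}]$ is a $u$-nilpotent $B$-module.
\item $B[u^{-1}]$ is a vertex algebra, and $B\to B[u^{-1}]$ is a homomorphism.
\item If $u_0$ is invertible on $X$, the action of $B$ extends uniquely to $B[u^{-1}]$.
\end{enumerate}
\end{lem}

\begin{proof}
For $v\in B$ we have
\[
[u_0,v_{(q)}]=\sum_{m\geqslant0}(-1)^m(u_{(m)}v)_{(q-1-m)}.
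\]
So $\operatorname{ad}u_0$ is nilpotent on the modes of $v$, uniformly in $q$. For $l\in\Z$ and $x\in X$, define
\[
v_{(q)}u_0^lx=\sum_{r\geqslant0}\binom lr u_0^{l-r}\bigl((-\operatorname{ad}u_0)^rv_{(q)}\bigr)x.
\]
This vanishes for $q\gg0$, uniformly in $l$. The module axioms, applied to $u_0^lx$ and multiplied by $u_0^{-l}$, are polynomial identities in $l$. They hold for $l\geqslant0$, hence for all $l$. This proves (1).

Suppose $u_0$ is invertible on $X$. Write $u(z)=u_0(1+\epsilon(z))$, where $\epsilon(z)$ has no constant term and locally nilpotent polar part. The binomial series defines fields $u(z)^l$ for all $l\in\Z$.

For $l\geqslant0$, the pole order of $u(z)^lv$ in $B$ is bounded independently of $l$, since only boundedly many polar factors can act nontrivially on $v$. So there is $d$ with
\[
(z-w)^d\,[u(z)^l,v(w)]=0\qquad\text{for all }l\geqslant0.
\]
Apply this to a vector, multiply by $u_0^{-l}$, and take a coefficient. The result is polynomial in $l$, so it vanishes for $l=-1$. Thus $u(z)^{-1}$ is local with respect to all fields of $B$.

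Now take $X=B[u^{-1}]$. The translation operator extends to it by the Leibniz rule. The fields of $B$ and $u(z)^{-1}$ are mutually local, translation covariant and regular on the vacuum. They generate $X$ from the vacuum, because $u_0\cdot(u^{-1})_{(-1)}$ is the identity plus a locally nilpotent operator formed from their modes. The reconstruction theorem \cite{FBZ} gives (2).

For (3), the fields of $B$ and $u(z)^{-1}$ on $X$ generate a vertex algebra $B^X$ acting on $X$, by \cite{Li2}. The nonnegative modes of $u$ and $u^{-1}$ are locally nilpotent on $B^X$, so $u_0$ is invertible on it. The map $B\to B^X$ therefore extends to a $B$-module map $B[u^{-1}]\to B^X$. This map preserves the vacuum and commutes with the generating fields, so it is a homomorphism. Uniqueness holds because $u^{-1}$ must act by $u(z)^{-1}$.
\end{proof}

\begin{thebibliography}{DLYZ}

\bibitem[Ad]{Ad} D.~Adamovi\'c, Realizations of simple affine vertex algebras and their modules: the cases $\widehat{sl(2)}$ and $\widehat{osp(1,2)}$, \emph{Comm. Math. Phys.} 366 (2019).

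\bibitem[ACF]{ACF} T.~Arakawa, T.~Creutzig and B.~Feigin, Urod algebras and translation of W-algebras, \emph{Forum Math. Sigma} 10 (2022).

\bibitem[ACL]{ACL} T.~Arakawa, T.~Creutzig and A.~Linshaw, W-algebras as coset vertex algebras, \emph{Invent. Math.} 218 (2019).

\bibitem[AF]{AF} T.~Arakawa and E.~Frenkel, Quantum Langlands duality of representations of W-algebras, \emph{Compositio Math.} 155 (2019).

\bibitem[ALY]{ALY} T.~Arakawa, C.~H.~Lam and H.~Yamada, Parafermion vertex operator algebras and W-algebras, \emph{Trans. Amer. Math. Soc.} 371 (2019).

\bibitem[AG]{AG} S.~Arkhipov and D.~Gaitsgory, Differential operators on the loop group via chiral algebras, \emph{Int. Math. Res. Not.} (2002).

\bibitem[Be]{Be} D.~Beraldo, Loop group actions on categories and Whittaker invariants, \emph{Adv. Math.} 322 (2017).

\bibitem[BN]{BN} D.~Butson and S.~Nair, Inverse Hamiltonian reduction for affine W-algebras in type A, preprint, 2025.

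\bibitem[CDR]{CDR} J.~Campbell, G.~Dhillon and S.~Raskin, Fundamental local equivalences in quantum geometric Langlands, \emph{Compositio Math.} 157 (2021), 2699--2732.

\bibitem[CG]{CG} T.~Creutzig and D.~Gaiotto, Vertex algebras for S-duality, \emph{Comm. Math. Phys.} 379 (2020).

\bibitem[DLYZ]{DLYZ} G.~Dhillon, Y.~W.~Li, Z.~Yun and X.~Zhu, Endoscopy for metaplectic affine Hecke categories, arXiv:2507.16667.

\bibitem[Fe]{Fe} Z.~Fehily, Inverse reduction for hook-type W-algebras, \emph{Comm. Math. Phys.} 405 (2024).

\bibitem[Fr]{Fr} E.~Frenkel, \emph{Langlands correspondence for loop groups}, Cambridge University Press, 2007.

\bibitem[FBZ]{FBZ} E.~Frenkel and D.~Ben-Zvi, \emph{Vertex algebras and algebraic curves}, second edition, American Mathematical Society, 2004.

\bibitem[FGa]{FGa} E.~Frenkel and D.~Gaiotto, Quantum Langlands dualities of boundary conditions, D-modules, and conformal blocks, arXiv:1805.00203.

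\bibitem[FG]{FG} E.~Frenkel and D.~Gaitsgory, Local geometric Langlands correspondence and affine Kac--Moody algebras, in \emph{Algebraic geometry and number theory}, Progr. Math. 253, 2006.

\bibitem[Ga]{Ga} D.~Gaitsgory, Quantum Langlands correspondence, arXiv:1601.05279.

\bibitem[GJ]{GJ} N.~Genra and T.~Juillard, Reduction by stages for affine W-algebras, preprint, 2025.

\bibitem[Li1]{Li1} H.~Li, Symmetric invariant bilinear forms on vertex operator algebras, \emph{J. Pure Appl. Algebra} 96 (1994).

\bibitem[Li2]{Li2} H.~Li, Local systems of vertex operators, vertex superalgebras and modules, \emph{J. Pure Appl. Algebra} 109 (1996).

\bibitem[Ma]{Ma} O.~Mathieu, Classification of irreducible weight modules, \emph{Ann. Inst. Fourier} 50 (2000).

\bibitem[Mo]{Mo} Y.~Moriwaki, Quantum coordinate ring in WZW model and affine vertex algebra extensions, \emph{Selecta Math.} 28 (2022).

\bibitem[OAI]{OAI} OpenAI, Global quantum geometric Langlands at irrational level, preprint, October 2026.

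\bibitem[Ra]{Ra} S.~Raskin, W-algebras and Whittaker categories, \emph{Selecta Math.} 27 (2021).

\bibitem[Se]{Se} A.~Semikhatov, Inverting the Hamiltonian reduction in string theory, preprint, 1994.

\bibitem[St]{St} A.~Stoyanovsky, Quantum Langlands duality and conformal field theory, arXiv:math/0610974.

\end{thebibliography}

\end{document}
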